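\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newcommand{\IC}{\mathbb C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\half}{\tfrac12}

\begin{document}
\title{Stable equivalence of iterated $\cW$-algebras}
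\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Creutzig, Diaconescu and Ma conjectured that successive quantum Hamiltonian
reductions at commuting nilpotent elements give the $\cW$-algebra of their sum,
up to free fields. A necessary and sufficient condition for this to hold is
found, for every reductive Lie algebra and every level. It is an inequality
between spins.

Their main conjecture, concerning the affine Laumon space of type
$r_0\geq\dots\geq r_{\ell-1}$, is true if $r_0-r_{\ell-1}\leq1$ and false
otherwise. The criterion also proves that every $\cW$-algebra of type $A$ is an
iterated hook-type reduction, functorially on the Kazhdan--Lusztig category.
\end{abstract}

\tableofcontents

\section{Introduction}

The algebra $\cW^k(\fg,f)$ contains currents for the reductive centralizer of
$f$, and can therefore be reduced a second time. The resulting iterated
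$\cW$-algebras were introduced by Creutzig, Diaconescu and Ma \cite{CDM} in
connection with the AGT correspondence for surface defects. These authors
computed the generating function $Z_{\bf r}$ of Poincar\'e polynomials of affine
Laumon spaces. They recognized it as the refined Verma character of a product
$\cW^k(\gl_N,f)\otimes B$, where $B$ is a commutative vertex algebra. Their main
conjecture, \cite[Conjecture 1.2]{CDM}, would place this product inside an
iterated $\cW$-algebra. More generally, \cite[Conjecture 4.5]{CDM} predicts that
any iterated $\cW$-algebra is \emph{stably equivalent} to an ordinary one, that
is, isomorphic to it after both are tensored with free field algebras. The
evidence is an identity of characters.

Several comparisons between one-step and multi-step reductions are known. Madsen
and Ragoucy \cite{MR} considered pairs of hook-type orbits. Creutzig, Fasquel,
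Linshaw and Nakatsuka conjectured that hook-type reductions, taken in decreasing
order, produce all $\cW$-algebras of type $A$, and proved this in small rank
\cite{CFLN}. Genra and Juillard \cite{GJ} established reduction by stages at all
levels under a compatibility condition on two good gradings. They observe that
this condition generally fails for iterated reductions, and they state a further
conjecture for that case. At generic level, Fasquel and Nakatsuka \cite{FN} and
Butson and Nair \cite{BN} related the $\cW$-algebras of adjacent orbits in type
$A$. Some iterated reductions of superalgebras, including a family with free
fermion factors, are identified in \cite{CKLSS}.

The present paper decides both conjectures of \cite{CDM}. A \emph{reduction datum}
consists of
\begin{itemize}
\item a chain $\fg=\fb_1\supset\dots\supset\fb_L\supset\fb_{L+1}=0$ of Lie
algebras of connected reductive groups $G=B_1\supset\dots\supset B_L$, and
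\item for each $i$, an $\fsl_2$-triple $(e_i,x_i,f_i)$ in $\fb_i$, possibly zero,
which commutes with $\fb_{i+1}$.
\end{itemize}
In \cite{CDM}, $\fb_{i+1}$ is the centralizer in $\fb_i$ of a subalgebra containing
$f_i$. Put $f=f_1+\dots+f_L$, and let
\[
\cW^\kappa_L=H_{f_L}\cdots H_{f_1}V^\kappa(\fg)
\]
be the iterated $\cW$-algebra, where $H_{f_i}$ is the reduction with respect to
$\fb_i$. The level $\kappa$ is an arbitrary invariant symmetric form on $\fg$.

For $i<L$, two commuting copies of $\fsl_2$ act on $\fb_i/\fb_{i+1}$. The first is
the $i$-th triple, and the second is the sum of all later triples. An irreducible
summand has spins $(a,b)$, in this order, and dimension $(2a+1)(2b+1)$. Borrowing
the terminology of Gaiotto and Witten \cite{GW}, the summand will be called
\[
\text{\emph{good} if } b\leq a,\qquad
\text{\emph{ugly} if } b=a+\half,\qquad
\text{\emph{bad} if } b\geq a+1 .
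\]
Then one has:

\begin{theo}\label{mainA} (Theorems \ref{goodthm} and \ref{badthm})
For any reduction datum and any level $\kappa$ the following are equivalent.
\begin{itemize}
\item[$(i)$] There is no bad summand.
\item[$(ii)$] $\cW^\kappa_L\cong\cW^\kappa(\fg,f)\otimes\beta\gamma^n$ for some
$n\geq0$.
\item[$(iii)$] $\cW^\kappa_L$ is stably equivalent to $\cW^\kappa(\fg,f)$.
\end{itemize}
When they hold, $2n$ is the number of ugly summands, and
$H_{f_L}\cdots H_{f_1}(M)\cong H_f(M)\otimes\beta\gamma^n$ naturally for all $M$ in
the Kazhdan--Lusztig category.
\end{theo}

For example, in $G_2$ one may reduce first at a short root vector and then at an
orthogonal long one, but not in the opposite order.

The main conjecture of \cite{CDM} concerns $\fg=\gl_N$, where
$N=m_1s_1+\dots+m_Ls_L$ with $0<s_1<\dots<s_L$ and $m_i>0$. The element $f_i$ has
$m_i$ Jordan blocks of size $s_i$. The conjecture asserts that
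\begin{equation}\label{eq:conj}
\cW^k_L\cong\cW^k(\gl_N,f)\otimes\bigotimes_{i<j}\beta\gamma^{m_im_j(s_j-s_i)}.
\end{equation}

\begin{theo}\label{mainB} (Corollary \ref{cdmcor} and Theorem \ref{laumonthm})
If $s_L-s_1\leq1$, then \eqref{eq:conj} holds at every level. If $s_L-s_1\geq2$, then
at every level the two sides are not even stably equivalent, and
$\cW^k(\gl_N,f)\otimes B$ is not a truncation of $\cW^k_L$.
\end{theo}

A truncation is a subalgebra generated by part of a minimal set of strong
generators, compatibly with the gradings; the precise definition is in Section
\ref{laumon}. The smallest counterexample to \eqref{eq:conj} occurs for $N=1+3$.
It is worked out in Example \ref{gl4}. If the blocks are instead taken in
decreasing order, all summands are good. This proves the conjectures of
\cite{CFLN} and \cite{GJ} mentioned above (Corollary \ref{hookcor}).

Section \ref{review} collects the required facts about reduction. Section
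\ref{exchange} proves $(i)\Rightarrow(ii)$ by a chain of explicit
quasi-isomorphisms. The argument is a chiral version of the root exchange of
Ginzburg, Rallis and Soudry \cite{GRS}, performed along a line of gradings as in the
work of Gomez, Gourevitch and Sahi \cite{GGS} on Whittaker models. The elementary
step is akin to the independence of a $\cW$-algebra from the choice of a
Lagrangian subspace \cite{AKM,GJ}.

Section \ref{varieties} proves $(iii)\Rightarrow(i)$. The associated variety of
$\cW^\kappa_L$ is an affine subspace of $\fg$. A bad summand forces it to meet a
nilpotent orbit which the Slodowy slice at $f$ misses. This is not detected by
characters. It parallels the extra singularities on Coulomb branches of bad gauge
theories found by Assel and Cremonesi \cite{AC}. An inequality between the spins of
commuting triples also appears in the study of nilpotent orbit closures by Fu,
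Juteau, Levy and Sommers \cite{FJLS}.

Sections \ref{glN} and \ref{laumon} specialize to $\gl_N$ and to affine Laumon
spaces, and two technical lemmas are proved in the appendices. The construction of
a vertex algebra action on the cohomology of these spaces, the other problem raised
in \cite{CDM}, is not addressed here.

\section{$\cW$-algebras}\label{review}

Fix a faithful representation $R$ of $G$ having the adjoint representation as a
summand, and put $(\xi|\eta)=\tr_R(\xi\eta)$. This form is nondegenerate on every
$\fb_i$. Identify $\fg$ with $\fg^*$ by $y\mapsto-(y|\cdot)$. Triples are normalized
by $[x,e]=e$, $[x,f]=-f$, $[e,f]=2x$. The eigenspaces of $\ad h$ are denoted by
$\fg_j(h)$, with the evident meaning of $\fg_{>j}(h)$ and so on. The Slodowy slice is
$S_f=f+\fg^e$, and $\cO_y$ is the adjoint orbit of $y$.

Let $\KL(\fg)$ be the category of graded $\widehat\fg$-modules of level $\kappa$ on
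which the action of $\fg[t]$ integrates to $G[[t]]$. A \emph{vertex algebra in}
$\KL(\fg)$ is a vertex algebra $V$ with a homomorphism $V^\kappa(\fg)\to V$ which makes
it an object of this category.

\subsection{BRST complexes}

For a symplectic vector space $E$, let $\Phi(E)$ be the vertex algebra freely
generated by $E$ with $[v_\lambda v']=\langle v,v'\rangle$. Thus
$\Phi(E)\cong\beta\gamma^n$ if $\dim E=2n$. A \emph{constraint} is a triple
$(\fu,E,\rho)$, where $\fu\subset\fg$ is a subalgebra consisting of nilpotent elements
and $\rho:\fu\to\IC\oplus E\oplus S^2E\subset\Phi(E)$ is a linear map with
$[\rho(\xi)_\lambda\rho(\eta)]=\rho([\xi,\eta])$.

Choose a basis $\xi_i$ of $\fu$. Let $F(\fu)$ be the ghost system generated by odd
fields $\varphi_\xi$, $\xi\in\fu$, and $\varphi^i$, with
$[\varphi_{\xi_i\,\lambda}\varphi^j]=\delta_{ij}$. For $M\in\KL(\fg)$ set
\[
C(M;\fu,E,\rho)=M\otimes\Phi(E)\otimes F(\fu).
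\]
The differential is $d=Q_{(0)}$, where
\begin{equation}\label{eq:Q}
Q=\sum_i(\xi_i+\rho(\xi_i))\varphi^i
-\frac12\sum_{i,j}:\!\varphi_{[\xi_i,\xi_j]}\varphi^i\varphi^j\!: .
\end{equation}

Put $\omega(\xi,\eta)=(f|[\xi,\eta])$. The constraint is \emph{linear} if
$\rho(\xi)=(f|\xi)+\iota(\xi)$ for a linear map $\iota:\fu\to E$. Such a map defines a
constraint exactly when
\begin{equation}\label{eq:linear}
\iota([\fu,\fu])=0,\qquad \langle\iota\xi,\iota\eta\rangle=\omega(\xi,\eta).
\end{equation}
The usual complex $C_f(M)$ of \cite{KW} belongs to the linear constraint with
$\fu=\fg_{>0}(x)$, $E=(\fg_{1/2}(x),\omega)$ and $\iota$ the projection. Its degree zero
cohomology is $H_f(M)$, and $\cW^\kappa(\fg,f)=H_f(V^\kappa(\fg))$.

\subsection{Properties}\label{properties}

For a vertex algebra $V$, let $R_V=V/C_2(V)$ be Zhu's Poisson algebra. The following
facts will be used.

\begin{enumerate}
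\item Suppose that a reductive subalgebra $\fb$ commutes with the triple. For
$\xi\in\fb$ let $q(\xi)\in S^2E$ be the element generating the action of $\xi$ on
$E=\fg_{1/2}(x)$. Then the fields
\begin{equation}\label{eq:currents}
I^\xi=\xi+\sum_j:\!\varphi_{[\xi,\xi_j]}\varphi^j\!:+\,q(\xi)
\end{equation}
are closed, and are currents for $\fb$ at a shifted level \cite[Theorem 2.1]{KW}. They
act integrably on each tensor factor, so $C_f(M)$ is a complex in $\KL(\fb)$.

\item For every level and every $M\in\KL(\fg)$, the complex $C_f(M)$ has cohomology
only in degree zero \cite{Ar1}. Hence $H_f$ is exact.

\item The classical reduction of a Poisson module $N$ over $\IC[\fg]$ with algebraic
$G$-action is $N\otimes_{\IC[\fg]}\IC[S_f]$. For finitely generated $M\in\KL(\fg)$,
the natural map from $H_f(M)/C_2H_f(M)$ to the classical reduction of $M/C_2M$ is an
isomorphism; see \cite{Ar1} and the summary in \cite[Section 6]{Ar2}. Every object is
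a union of finitely generated ones. Therefore, for a vertex algebra $V$ in $\KL(\fg)$,
the natural Poisson homomorphism
\[
R_{H_f(V)}\longrightarrow R_V\otimes_{\IC[\fg]}\IC[S_f]
\]
is surjective.

\item Let $\mu:Z\to\fg$ be the moment map of a smooth affine Hamiltonian Poisson
$G$-variety. Then $\mu^{-1}(S_f)$ is a Poisson transversal in $Z$, and its coordinate
ring is the classical reduction of $\IC[Z]$ \cite{GG}, \cite[Section 3]{CR}. In
particular it is transverse to the symplectic leaves, and its Poisson tensor has the
same corank as that of $Z$ at each of its points.
\end{enumerate}

Property (2) and the surjectivity in (3) extend from simple to reductive Lie algebras
by treating the simple ideals one at a time, using the next lemma.

\begin{lemm}\label{doublelemm}
Let $(e',x',f')$ be a triple in $\fb$. The total complex $C_{f'}(C_f(V))$ has
cohomology $H_{f'}H_f(V)$, as a vertex algebra. The same holds for $V$-modules in
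$\KL(\fg)$.
\end{lemm}

{\it Proof}. Let $N$ be any complex in $\KL(\fb)$. The truncation $\tau_{\leq0}$ of
$C_{f'}(N)$ in the $f'$-direction maps both to $C_{f'}(N)$ and to the complex
$H_{f'}(N^\bullet)$. By (2), both maps are quasi-isomorphisms if $N$ is bounded. Every
complex is a filtered union of bounded subcomplexes, so this is true for all $N$. As
$H_{f'}$ is exact, $C_{f'}$ preserves quasi-isomorphisms. Now apply $C_{f'}$ to the
quasi-isomorphisms of differential graded vertex algebras
$C_f(V)\leftarrow\tau_{\leq0}C_f(V)\to H_f(V)$, and to their analogues for modules.
\hfill $\Box$

\medskip
Given a reduction datum, let $\fp_i$ be the orthogonal complement of $\fb_{i+1}$ in
$\fb_i$, and put $e=\sum e_i$, $x=\sum x_i$. The summands of $\fb_i/\fb_{i+1}$ are
regarded as subspaces of $\fp_i$. The sum of the triples with index $i\geq2$ is denoted
by $(e',x',f')$.

\section{Root exchange}\label{exchange}

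Throughout this section $V$ is a vertex algebra in $\KL(\fg)$. Every map constructed
below is natural in $V$. It comes with a compatible map for each $V$-module $M$ lying
in $\KL(\fg)$, which is natural in $M$.

\subsection{Cancellation}

\begin{lemm}\label{cancel}
Let $(\fu,E,\rho)$ be a constraint. Let $\gamma\in E$ be such that
$[\rho(\xi)_\lambda\gamma]$ is a scalar $\ell(\xi)$ for all $\xi\in\fu$. Suppose that
there is $y\in\fu$ with $\ell(y)=1$ and $\rho(y)\in\IC\oplus E$. Put $\fu'=\ker\ell$ and
$E'=\gamma^\perp/\IC\gamma$, and let $\rho'$ be obtained from $\rho|_{\fu'}$ by setting
$\gamma=0$. Then there is a quasi-isomorphism of differential graded vertex algebras
\[
C'=C(V;\fu',E',\rho')\longrightarrow C=C(V;\fu,E,\rho).
\]
\end{lemm}

{\it Proof}. The Jacobi identity gives $\ell([\fu,\fu])=0$. For $\xi\in\fu'$ the element
$\rho(\xi)$ commutes with $\gamma$, so it lies in
$\IC\oplus\gamma^\perp\oplus S^2\gamma^\perp$. Hence $(\fu',E',\rho')$ is a constraint.

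Let $\beta\in E$ be the linear part of $\rho(y)$. Then $\langle\beta,\gamma\rangle=1$,
and $E'$ is identified with $\{\beta,\gamma\}^\perp$. Complete $y$ to a basis of $\fu$ by
a basis $\xi_j$ of $\fu'$. Let $\psi=\varphi_y$, and let $\psi^*$ be the dual ghost.
From \eqref{eq:Q},
\[
d\gamma=\psi^*,\qquad
Y:=d\psi=y+\rho(y)+\sum_j:\!\varphi_{[y,\xi_j]}\varphi^j\!: .
\]
The last sum involves only ghosts of $\fu'$, so $Y$ commutes with $\psi$ and $\psi^*$.
Applying $d$ to $[Y_\lambda\psi]=0$ gives $[Y_\lambda Y]=0$. Also
$[Y_\lambda\gamma]=1$. Thus $Y,\gamma,\psi,\psi^*$ generate a product $T$ of a
$\beta\gamma$-system and a pair of free fermions. It is stable under $d$, which pairs
its generators. Consequently $H(T)=\IC$.

The modes with index $n\geq0$ of these four fields act locally nilpotently on $C$. This
is clear except for $Y_{(n)}$, which is a sum of operators on the three tensor factors.
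On $V$ one has $yt^n$, which is locally nilpotent because $y$ is nilpotent and $V$ is
integrable. On $\Phi(E)$ one has $\beta_{(n)}$. On $F(\fu)$ one has an operator which
lowers conformal weight if $n>0$, and is the derivation induced by $\ad y$ if $n=0$.
Moreover, each vector is killed by all but finitely many of these modes. The
Stone--von Neumann lemma now gives
\[
C=T\otimes C^0,
\]
where $C^0$ is the commutant of $T$. This is a tensor product of complexes, so
$C^0\to C$ is a quasi-isomorphism.

It remains to identify $C^0$. Let $K$ be the commutant of $\gamma$ and $\psi^*$, and let
$T_0=\IC[\partial^j\gamma,\partial^j\psi^*]_{j\geq0}$. The two tensor decompositions of
$C$ give
\[
K=T_0\otimes C^0=T_0\otimes V\otimes\Phi(E')\otimes F(\fu').
\]
The ideal $I\subset K$ generated by the central elements $\gamma,\psi^*$ is stable
under $d$, and $C^0\cong K/I\cong C'$ as vertex algebras. The element $Q-\beta\psi^*$
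lies in $K$, and its image in $K/I$ is the element \eqref{eq:Q} for $C'$. The operator
$(\beta\psi^*)_{(0)}$ maps $K$ into $I$. So the differentials agree.

For a module the argument is identical, with commutants replaced by the joint kernels
of the nonnegative modes.
\hfill $\Box$

\medskip
Applying the lemma successively to a basis of $\Gamma$ yields the following.

\begin{lemm}\label{linearcancel}
Let $(\fu,E,\rho)$ be a linear constraint. Let $\Gamma\subset E$ be an isotropic subspace
such that the map $\fu\to\Gamma^*$, $\xi\mapsto\langle\iota\xi,\cdot\rangle$, is
surjective, and let $\fu'$ be its kernel. Then the complex of the induced linear
constraint on $(\fu',\Gamma^\perp/\Gamma)$ is quasi-isomorphic to $C(V;\fu,E,\rho)$.
\end{lemm}

\subsection{Two reductions}

\begin{prop}\label{twostep}
Let $L=2$, and suppose that there is no bad summand. Then the number of ugly summands
is an even number $2n$, and $H_{f_2}H_{f_1}(V)\cong H_f(V)\otimes\beta\gamma^n$.
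\end{prop}

{\it Proof}. Write $\fb=\fb_2$, $\fp=\fp_1$ and $\fn=\fb_{>0}(x_2)$. Let $\fp_{\mu,\nu}$ be
the joint eigenspaces of $(x_1,x_2)$. For $0\leq s\leq1$ put
\[
x(s)=x_1+sx_2,\qquad \fu_s=\fn\oplus\fp_{\geq1/2}(x(s)),\qquad P_s=\fp_{1/2}(x(s)).
\]
Each $\fu_s$ is a subalgebra. Decompose $P_s=P_s^-\oplus P^0\oplus P_s^+$ according to
the sign of $\nu$. The middle term $P^0=\fp_{1/2,0}$ does not depend on $s$. Finally, let
$E_s=\fb_{1/2}(x_2)\oplus P_s$, and let $\iota:\fu_s\to E_s$ be the projection.

Write $\omega=\omega_1+\omega_2$, where $\omega_i=(f_i|[\cdot,\cdot])$. The form
$\omega_1$ has $\fb$ in its kernel, and pairs the weight $(\mu,\nu)$ with $(1-\mu,-\nu)$.
The form $\omega_2$ vanishes on $\fb\times\fp$, and pairs $(\mu,\nu)$ with
$(-\mu,1-\nu)$.

\medskip\noindent{\it Step 1: $0<s<1$.}
On $\fp$, the form $\omega_1$ pairs $x(s)$-degrees with sum $1$, while $\omega_2$ pairs
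degrees with sum $s<1$. Hence on $\fp_{\geq1/2}(x(s))$ the form $\omega$ equals
$\omega_1$ and factors through $P_s$.

Its kernel on $P_s$ is $P_s\cap\fg^{f_1}$. In a summand of spins $(a,b)$, a vector killed
by $f_1$ has degree at most
\[
-a+sb\leq-a+s(a+\half)<\half .
\]
So $(E_s,\omega)$ is symplectic. Furthermore $\iota([\fu_s,\fu_s])=0$, because $\fn$ has
positive $x(s)$-degree. Thus \eqref{eq:linear} holds and one obtains a linear
constraint. Let $C_s$ be its complex.

There are finitely many $s$ with $P_s\neq P^0$, and between two consecutive ones the
constraint does not change. At such a value, $P_s^+$ and $P_s^-$ are isotropic and dual
to each other. For small $\epsilon>0$,
\[
\fu_{s\pm\epsilon}=\fn\oplus\fp_{>1/2}(x(s))\oplus P^0\oplus P_s^\pm .
\]
Lemma \ref{linearcancel} with $\Gamma=P_s^\pm$ gives quasi-isomorphisms
$C_{s-\epsilon}\to C_s\leftarrow C_{s+\epsilon}$. Hence all $C_s$ with $0<s<1$ have the
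same cohomology.

\medskip\noindent{\it Step 2: $s=0$.}
Here $\fu_0=\fn\ltimes\fg_{>0}(x_1)$ and $P_0=\fg_{1/2}(x_1)$. By \eqref{eq:Q} and
\eqref{eq:currents}, the total complex $C_0=C_{f_2}(C_{f_1}(V))$ is the complex of the
constraint $(\fu_0,E_0,\rho)$ with
\[
\rho(\xi)=(f|\xi)+\iota(\xi)+q(\xi).
\]
The form on $P_0$ is $\omega_1$. The element $q(\xi)\in S^2P_0$ generates the action of
$\xi$ if $\xi\in\fn$, and is zero if $\xi\in\fg_{>0}(x_1)$.

Apply Lemma \ref{cancel} successively, with $\gamma$ running through a homogeneous basis
of $P_0^+$ in order of decreasing $\nu$. At each stage $\gamma$ has maximal $\nu$ in what
remains of $P_0$. It is therefore killed by $\fn$ and commutes with $q(\fn)$. The element
$y$ can be taken in $P_0^-$, where $\rho$ has no quadratic part. At the end only $P^0$
remains, and $\fn$ acts on this subquotient by zero because it raises $\nu$. So the
quadratic terms have disappeared, and the resulting complex is $C_\epsilon$. By Lemma
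\ref{doublelemm},
\[
H(C_\epsilon)\cong H_{f_2}H_{f_1}(V).
\]

\medskip\noindent{\it Step 3: $s=1$.}
The linear constraint on $\fu_1=\fg_{>0}(x)$ and $E_1=\fg_{1/2}(x)$ is that of $C_f(V)$,
whereas
\[
\fu_{1-\epsilon}=\fn\oplus\fp_{>1/2}(x)\oplus P^0\oplus P_1^- .
\]
On $P^0\oplus P_1^-$ the form $\omega_2$ vanishes, and $\omega_1$ has kernel $P_1^-$. Let
$D$ be a complement to $P_1^-$ in the $\omega$-orthogonal of $P^0\oplus P_1^-$ inside the
symplectic space $P_1$. Then $D$ is symplectic and $\dim D=\dim P_1^+-\dim P_1^-$.

For $\nu>0$, a summand of spins $(a,b)$ contains the weights $(\half-\nu,\nu)$ and
$(\half+\nu,-\nu)$ equally often, unless $\nu=a+\half$ and $b-\nu$ is a nonnegative
integer. In that case it contains only the first. Since there is no bad summand, it
follows that $\dim D$ is the number of ugly summands. Write $\dim D=2n$.

Let $\overline D$ be $D$ with the opposite form. Enlarge $E_1$ to $E_1\oplus\overline D$
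without changing $\rho$. The complex becomes $C_f(V)\otimes\Phi(\overline D)$, with zero
differential on the second factor. The subspace
\[
\Gamma=P_1^-\oplus\{(v,v)\,|\,v\in D\}\subset E_1\oplus\overline D
\]
is isotropic. It projects injectively to $E_1$, so $\fu_1\to\Gamma^*$ is surjective. The
orthogonal of $P_1^-\oplus D$ in $E_1$ is $\fb_{1/2}(x_2)\oplus P^0\oplus P_1^-$. Hence
the kernel of $\fu_1\to\Gamma^*$ is $\fu_{1-\epsilon}$, and
$\Gamma^\perp/\Gamma=\fb_{1/2}(x_2)\oplus P^0$. Lemma \ref{linearcancel} yields
\[
H(C_{1-\epsilon})\cong H_f(V)\otimes\Phi(\overline D).
\]
The three steps together prove the claim.
\hfill $\Box$

\medskip
All choices in this proof can be made homogeneous for $x$ and for any torus of $G$
which normalizes $\fb$ and fixes both triples. The isomorphism then preserves the
conformal weights defined by $x$ and is equivariant for that torus.

\subsection{The general case}

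\begin{theo}\label{goodthm}
Suppose that a reduction datum has no bad summand, and let $2n$ be the number of ugly
ones. For any vertex algebra $V$ in $\KL(\fg)$, and any $V$-module $M$ in $\KL(\fg)$,
there are compatible natural isomorphisms
\[
H_{f_L}\cdots H_{f_1}(V)\cong H_f(V)\otimes\beta\gamma^n,\qquad
H_{f_L}\cdots H_{f_1}(M)\cong H_f(M)\otimes\beta\gamma^n .
\]
\end{theo}

{\it Proof}. Use induction on $L$. Apply the statement for the chain
$\fb_2\supset\dots\supset\fb_L$ to the vertex algebra $H_{f_1}(V)$ in $\KL(\fb_2)$. It
identifies the left hand side with $H_{f'}H_{f_1}(V)\otimes\beta\gamma^{n'}$, where $2n'$
counts the ugly summands of $\fp_2,\dots,\fp_{L-1}$. The summands of the two-step datum
$(\fg,f_1),(\fb_2,f')$ are exactly those of $\fp_1$. So Proposition \ref{twostep}
completes the induction.
\hfill $\Box$

\section{Associated varieties}\label{varieties}

\subsection{The iterated slice}

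For an arbitrary reduction datum, define the affine space
\[
X=f+\fp_1^{e_1}\oplus\dots\oplus\fp_L^{e_L}\subset\fg,
\]
and put $\Omega=G\cdot X$.

\begin{prop}\label{Xprop}
At every level, $R_{\cW^\kappa_L}\cong\IC[X]$. The variety $X$ is transverse to the
adjoint orbits, and its Poisson tensor has corank $\dim\fg^y$ at $y$. The set $\Omega$ is
open, is stable under nonzero scalars, and contains $f+\fg_{>-1}(x)$.
\end{prop}

{\it Proof}. Let
\[
X_i=f_1+\dots+f_i+\fp_1^{e_1}\oplus\dots\oplus\fp_i^{e_i}\oplus\fb_{i+1},
\]
so that $X_0=\fg$ and $X_L=X$. The moment map of $B_i$ on $X_{i-1}$ is the projection to
$\fb_i$. The preimage of the Slodowy slice of $\fb_i$ at $f_i$ is $X_i$. Property (4) of
Section \ref{properties} gives the transversality and the corank. Property (3) gives a
surjective Poisson homomorphism $R_{\cW^\kappa_L}\to\IC[X]$. By Lemma \ref{genlemm} with
$U=0$, the source is generated by at most $\dim X$ elements. Since the target is a
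polynomial ring in $\dim X$ variables, the map is an isomorphism.

Transversality implies that $\Omega$ is open. The Kazhdan action
$y\mapsto t^2\Ad(t^{2x})y$ preserves $X$, so $\Omega$ is stable under scalars. This action
contracts $f+\fg_{>-1}(x)$ to the point $f\in\Omega$, which proves the last claim.
\hfill $\Box$

\subsection{An additional nilpotent orbit}

For $h\in\fg$ semisimple with real eigenvalues on $R$, write $\|h\|^2=(h|h)$. For a
nilpotent $y$, let $x_y$ be the semisimple member of a triple whose last member is $y$.
Lemma \ref{normlemm} provides two inequalities:
\begin{align}
y\in\fg_{\leq-1}(h)\quad&\Longrightarrow\quad\|x_y\|\leq\|h\|,\label{eq:norm1}\\
y'\in\overline{\cO}_y\setminus\cO_y\quad&\Longrightarrow\quad
\|x_{y'}\|<\|x_y\|.\label{eq:norm2}
\end{align}

\begin{prop}\label{badpoint}
If there is a bad summand, then $X$ contains a nilpotent element $y$ with
$\|x_y\|<\|x\|$. In particular $f\notin\overline{\cO}_y$.
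\end{prop}

{\it Proof}. Suppose that the bad summand lies in $\fp_i$, and that $y_i\in\fb_i$ has the
required property for the chain starting at $\fb_i$. Then $f_1+\dots+f_{i-1}+y_i$ has it
for the whole chain, because commuting triples are orthogonal. So one may assume that
$i=1$. It also suffices to find $y$ in $\Omega$. Let $(a,b)$ be the spins of the summand.

\medskip\noindent{\it Case 1: $b=a+1$.}
Grade $\fg$ and $R$ by $x$, and let $G_0$ be the centralizer of $x$. The orbit
$G_0\cdot f$ is open and dense in $\fg_{-1}$. Define a polynomial on $\fg_{-1}$ by
\[
P(y)=\prod_{j>0}\det\big(y^{2j}:R_j\to R_{-j}\big)^{2j}.
\]
One has $P(f)\neq0$. On each $R_m$, the rank of a power of $y\in\fg_{-1}$ is at most that
of the same power of $f$. Hence $P(y)=0$ implies
$y\in\overline{\cO}_f\setminus\cO_f$. By \eqref{eq:norm2}, it is enough to show that $P$ is
nonconstant on an affine subspace of $X\cap\fg_{-1}$.

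For $y=\Ad(g)f$ with $g\in G_0$, put $e(y)=\Ad(g)e$, so that $[e(y),y]=2x$. The
semi-invariance of $P$ gives, for $z\in\fg_0$,
\[
d\log P_y([z,y])=-2(x|z)=(e(y)\,|\,[z,y]).
\]
Thus $d\log P_y=(e(y)|\cdot)$. The Hessian of $\log P$ at $f$ is therefore
\begin{equation}\label{eq:hess}
\mathrm{Hess}([z,f],w')=([z,e]\,|\,w')=(z\,|\,[e,w']).
\end{equation}

The isotypic component of spins $(a,b)$ in $\fp_1$ has weight vectors
$u_i\otimes v_j\otimes m$, where $f_1u_i=u_{i-1}$, $f'v_j=v_{j-1}$, and $m$ belongs to the
multiplicity space. The form on this component is the product of the invariant forms on
the first two factors and a nondegenerate form on the third. Put
\[
w_m=u_a\otimes v_{-a-1}\otimes m,\qquad
z_m=\sum_{i=-a}^{a}(-1)^{a-i}\,u_i\otimes v_{-i}\otimes m .
\]
Then $w_m\in\fp_1^{e_1}\cap\fg_{-1}$, and $[f,z_m]=w_m$ by telescoping. Moreover
$[e,w_{m'}]$ is a nonzero multiple of $u_a\otimes v_{-a}\otimes m'$. This vector pairs only
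with the term $i=-a$ of $z_m$. By \eqref{eq:hess}, $\mathrm{Hess}(w_m,w_{m'})$ is a nonzero
multiple of the pairing of $m$ with $m'$. So $P$ is nonconstant on the affine space
$\{f+w_m\}\subset X$.

\medskip\noindent{\it Case 2: $b>a+1$.}
Choose $0\neq w\in\fp_1^{e_1}$ of weight $(a,-b)$ for $(x_1,x')$, and put
\[
s=\frac{a+1}{b}<1,\qquad h=x_1+sx',\qquad F=f_1+w .
\]
Grade $\fg$ by $h$. Then $F\in\fg_{-1}$ and $f'\in\fg_{-s}$. The first claim is that
\begin{equation}\label{eq:family}
F+f'+\fg_{>-s}\subset\Omega .
\end{equation}
Since $F\in S_{f_1}$, transversality gives $\fg_j=[F,\fg_{j+1}]+\fg^{e_1}_j$ for all $j$.
Let $j>-s$ and $\eta\in\fg_{j+1}$. Conjugation by $\exp\eta$ changes a point of
$F+f'+\fg_{>-s}$ by $[\eta,F]$ in degree $j$, and leaves its lower degrees unchanged.
Proceeding degree by degree, every such point is conjugate to a point of
\[
F+f'+\fg^{e_1}_{>-s}\ \subset\ f_1+\fp_1^{e_1}+\big(f'+(\fb_2)_{>-1}(x')\big).
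\]
By Proposition \ref{Xprop} for the chain starting at $\fb_2$, the last term can be
conjugated by $B_2$ into $f'+\bigoplus_{i\geq2}\fp_i^{e_i}$. The group $B_2$ preserves
$f_1+\fp_1^{e_1}$, so \eqref{eq:family} follows.

Next complete $F$ to a triple $(e_F,x_F,F)$ with $e_F\in\fg_1$ and $x_F\in\fg_0$. The element
$\zeta=h-x_F$ commutes with this triple. Write
\[
f'=f''+[F,\eta],\qquad f''\in\fg^{e_F}_{-s},\quad\eta\in\fg_{1-s},
\]
and set $y=F+f''$. Then $\exp(-\ad\eta)y\in F+f'+\fg_{\geq1-2s}$. As $1-2s>-s$, the
inclusion \eqref{eq:family} shows that $y\in\Omega$.

Consider the element $h'=x_F+s^{-1}\zeta$. It acts on $F$ by $-1$. A component of $f''$ of
$x_F$-weight $j\geq0$ has $\zeta$-weight $-s-j$, and hence $h'$-weight
$-1-j(s^{-1}-1)\leq-1$. Therefore $y\in\fg_{\leq-1}(h')$, and $y$ is nilpotent. The
orthogonality relations $(x_1|x')=(x_F|\zeta)=0$ give
\[
\|x_1\|^2+s^2\|x'\|^2=\|h\|^2=\|x_F\|^2+\|\zeta\|^2 .
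\]
Eliminating $\|\zeta\|^2$, one finds
\[
\|h'\|^2=\|x\|^2-(s^{-2}-1)\big(\|x_F\|^2-\|x_1\|^2\big).
\]
Finally, $F$ is a nilpotent point of $S_{f_1}$ other than $f_1$, so
$f_1\in\overline{\cO}_F\setminus\cO_F$. By \eqref{eq:norm2}, $\|x_1\|<\|x_F\|$. Then
\eqref{eq:norm1} gives $\|x_y\|\leq\|h'\|<\|x\|$.
\hfill $\Box$

\subsection{Failure of stable equivalence}

The associated variety of a vertex superalgebra is the reduced spectrum of the even part
of its Zhu Poisson algebra. A \emph{free field algebra} is a vertex superalgebra freely
generated by finitely many fields whose operator products involve only the identity. Its
associated variety is an affine space with a constant Poisson tensor. All that will be
used is that this variety is smooth, irreducible and of constant rank.

Recall that a sheet of $\fg$ is an irreducible component of a locus of constant orbit
dimension. By \cite{BK,Bo}, each sheet $\cS$ contains a unique nilpotent orbit $\cO$. The
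nilpotent elements of $\overline\cS$ form $\overline\cO$, and $\cO$ lies in the closure of
$\IC^\times\cO_z$ for every $z\in\cS$.

\begin{theo}\label{badthm}
If there is a bad summand, then $\cW^\kappa_L$ is not stably equivalent to
$\cW^\kappa(\fg,f)$ at any level.
\end{theo}

{\it Proof}. For a smooth irreducible Poisson variety $Z$, let $Z_r$ be the closed locus
where the corank exceeds its generic value by at least $r$. Let $\delta(Z)$ be the largest
$r$ with $Z_r\neq\emptyset$. Call a point of $Z$ a \emph{center} if it lies on every
irreducible component of every nonempty $Z_r$. Neither $\delta(Z)$ nor the existence of a
center is affected by taking a product with a smooth irreducible Poisson variety of
constant rank. Applied to associated varieties, both are thus invariants of stable
equivalence.

The associated variety of $\cW^\kappa(\fg,f)$ is $S_f$. The Kazhdan action preserves the
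components of each $(S_f)_r$ and contracts them to $f$. So $f$ is a center, and
$\delta(S_f)=\dim\fg^f-\operatorname{rk}\fg$.

Assume that the two algebras are stably equivalent. By Proposition \ref{Xprop}, $X$ then
has a center $p$, and $\dim\fg^z\leq\dim\fg^f$ for all $z\in X$. Take an irreducible
component of $\{z\in X\,|\,\dim\fg^z\geq\dim\fg^f\}$ through $f$. It has constant orbit
dimension, so it lies in a sheet. It also contains $p$. Hence $f$ lies in the closure of
$\IC^\times\cO_p$.

Let $y$ be as in Proposition \ref{badpoint}, and take an irreducible component of
$\{z\in X\,|\,\dim\fg^z\geq\dim\fg^y\}$ through $y$. Its dense open subset where equality
holds lies in a sheet $\cS$ containing $y$. Therefore $p\in\overline\cS$. Since
$\overline\cS$ is stable under $G\times\IC^\times$, it follows that $f\in\overline\cS$. But
then $f\in\overline\cO_y$, a contradiction.
\hfill $\Box$

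\medskip
The implication $(ii)\Rightarrow(iii)$ being trivial, Theorem \ref{mainA} is proved.

\section{The iterated $\cW$-algebras of $\gl_N$}\label{glN}

Let $\IC^N=V_1\oplus\dots\oplus V_L$, and let $f_i\in\gl(V_i)$ be arbitrary nilpotent
elements. Take $\fb_i$ to be the centralizer of $\gl(V_1)\oplus\dots\oplus\gl(V_{i-1})$.

\begin{theo}\label{glthm}
At any level, $\cW^k_L$ is stably equivalent to $\cW^k(\gl_N,f)$ if and only if $s'\leq s+1$
whenever $i<j$, $f_i$ has a Jordan block of size $s$, and $f_j$ has a Jordan block of size
$s'$. In that case
\[
\cW^k_L\cong\cW^k(\gl_N,f)\otimes\beta\gamma^n,
\]
where $n$ is the number of such pairs of blocks with $s'=s+1$.
\end{theo}

{\it Proof}. For $i<L$ one has
\[
\fb_i/\fb_{i+1}\cong\fsl(V_i)\oplus\bigoplus_{j>i}\big(\Hom(V_i,V_j)\oplus\Hom(V_j,V_i)\big).
\]
The summands of $\fsl(V_i)$ have $b=0$. Each pair of blocks contributes two summands of
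spins $\big(\frac{s-1}2,\frac{s'-1}2\big)$. Now apply Theorem \ref{mainA}.
\hfill $\Box$

\begin{coro}\label{cdmcor}
The isomorphism \eqref{eq:conj} holds, at every level, if $L=1$ or if $L=2$ and $s_2=s_1+1$.
In all other cases its two sides are not stably equivalent at any level.
\end{coro}

\begin{exam}\label{gl4}\normalfont
Take $L=2$, $m_1=m_2=1$ and $(s_1,s_2)=(1,3)$. Then $f_1=0$, and $\cW^k_2$ is the principal
reduction of $V^k(\gl_4)$ with respect to $\gl_3$. The variety $X$ consists of the matrices
whose $\gl_3$ block lies in the principal slice. Let $u$ be a basis of $V_1$, and let
$v_1,v_2,v_3$ be a Jordan basis of $V_2$. Then $X$ contains the maps
\[
y:\quad v_1\mapsto v_2+cu,\qquad v_2\mapsto v_3,\qquad u\mapsto c'v_3,\qquad v_3\mapsto0 .
\]
One has $y^2v_1=(1+cc')v_3$. For $cc'=-1$ the Jordan type of $y$ is $(2,2)$, so the Poisson
tensor of $X$ has corank $8$ there. On $S_f\times\IC^4$, the associated variety of the right
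hand side of \eqref{eq:conj}, the corank never exceeds $6$.
\end{exam}

The computation of spins is the same in $\fsl_N$ when $\fb_i=\fsl(V_i\oplus\dots\oplus V_L)$.
If the block sizes do not increase, all summands are good. Theorem \ref{goodthm} then gives
both parts of \cite[Conjecture A]{CFLN}, as well as the conjecture in
\cite[Section 1.4]{GJ}:

\begin{coro}\label{hookcor}
Let $f\in\fsl_N$ be nilpotent. Divide its Jordan blocks, listed by nonincreasing size, into
consecutive groups defining $f_1,\dots,f_L$. Then at every level
\[
H_{f_L}\cdots H_{f_1}V^k(\fsl_N)\cong\cW^k(\fsl_N,f),
\]
and the functors $H_{f_L}\cdots H_{f_1}$ and $H_f$ on $\KL(\fsl_N)$ are isomorphic.
\end{coro}

\section{Comparison to affine Laumon spaces}\label{laumon}

Return to the datum of \eqref{eq:conj}. The corresponding affine Laumon space has type
${\bf r}$, in which $s_L,\dots,s_1$ are repeated $m_L,\dots,m_1$ times. Let $T$ be the torus
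acting by a scalar on each $V_i$. Let $B$ be the commutative vertex algebra freely generated by
\[
n=\sum_{i<j}m_im_j(s_j-s_i)
\]
fields, of which $m_im_j(s_j-s_i)$ have the $T$-weight of $\Hom(V_j,V_i)$. By
\cite[Proposition 5.1]{CDM}, the series $Z_{\bf r}$ is the refined Verma character of
$\cW^k(\gl_N,f)\otimes B$.

In \cite{CDM} this algebra is to be placed inside $\cW^k_L$ by discarding the fields $\gamma$ in
\eqref{eq:conj}. One may ask whether such a subalgebra exists even when \eqref{eq:conj} fails.
Call an embedding
\[
\cW^k(\gl_N,f)\otimes B\longrightarrow\cW^k_L
\]
a \emph{truncation} if it is $T$-equivariant, preserves conformal weights on the first factor,
and maps a set of free generators into a set of $\dim X$ strong generators of $\cW^k_L$.

\begin{theo}\label{laumonthm}
At any level, a truncation exists if and only if $s_L-s_1\leq1$.
\end{theo}

{\it Proof}. The case $L=1$ is trivial. If $L=2$ and $s_2=s_1+1$, use the homogeneous isomorphism
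of Proposition \ref{twostep}. The space $\overline D$ has two opposite $T$-weights. Its weight
spaces are Lagrangian, and one of them generates $B$.

Now let $s_L-s_1\geq2$, and suppose that a truncation exists. By Proposition \ref{Xprop} it
induces a Poisson morphism
\[
\phi:X\longrightarrow S_f\times\IC^n
\]
which is a coordinate projection in suitable coordinates. The bracket on $\IC^n$ is zero.
Counting dimensions gives $\dim X=\dim S_f+2n$, so the fibers of $\phi$ have dimension $n$.

Let $J=\IC[\gl_N]^{GL_N}$, and let $J_X$ and $J_S$ be its restrictions to $X$ and $S_f$. Both are
isomorphic to $J$. The Poisson center of $\IC[S_f]$ is $J_S$ \cite{PPY}. At a general point of
$X$, the differentials of the functions in $\phi^*(J_S\otimes\IC[\IC^n])$ span a space of
dimension $N+n$. The Poisson tensor maps this space into $\ker d\phi$, which has dimension $n$.
The kernel of the Poisson tensor has dimension $N$, so it is contained in this space.

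Consequently each element of $J_X$ is constant along the fibers of $\phi$. It is thus the
pullback of a function on $S_f\times\IC^n$, which is necessarily central and $T$-invariant. The
$T$-weights of the generators of $B$ lie in an open half-space, so $J_X\subset\phi^*J_S$. An
invariant of degree $j$ has conformal weight $j$ on both sides. Comparing dimensions in each
degree gives $J_X=\phi^*J_S$ as graded rings.

Let $y\in X$ be as in Proposition \ref{badpoint}, and let $z\in S_f$ be the first component of
$\phi(y)$. All invariants of positive degree vanish at $z$, so $z$ is nilpotent and
$f\in\overline\cO_z$. The map $\phi$ is a submersion, and both $X$ and $S_f$ are transverse to the
orbits. Hence the filtrations of $J$ by order of vanishing at $y$ and at $z$ correspond under a
graded automorphism of $J$.

Consider a nilpotent element of Jordan type $\lambda_1\geq\lambda_2\geq\cdots$. The coefficient of
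degree $j$ of the characteristic polynomial vanishes there to order
\[
o_\lambda(j)=\min\{i\,|\,\lambda_1+\dots+\lambda_i\geq j\},
\]
and the initial terms of these coefficients are algebraically independent \cite[Section 4]{PPY}.
The associated bigraded ring of $J$ therefore has Hilbert series
$\prod_{j=1}^N(1-q^jt^{o_\lambda(j)})^{-1}$, which determines $\lambda$. So $y$ and $z$ are
conjugate. This contradicts $f\notin\overline\cO_y$.
\hfill $\Box$

\medskip
In conclusion, the identification of $Z_{\bf r}$ with the refined Verma character of a truncated
iterated $\cW$-algebra, proposed in \cite[(1.8)]{CDM}, holds unconditionally when
$r_0-r_{\ell-1}\leq1$. For every other type the truncation does not exist. No claim is made about
embeddings which are not truncations.

\appendix

\section{Strong generators}

This section proves the bound on generators used in Proposition \ref{Xprop}. Some care is needed
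because $\cW^\kappa_L$ may have generators of nonpositive conformal weight.

Let $U$ be a finite-dimensional $G$-module with a commuting action of a torus $T$. Regard $U$ as an
abelian ideal of $\fg\ltimes U$, and extend $\kappa$ by zero.

\begin{lemm}\label{genlemm}
The vertex algebra $H_{f_L}\cdots H_{f_1}V^\kappa(\fg\ltimes U)$ is strongly generated by at most
$\dim X+\dim U$ eigenvectors of $T$.
\end{lemm}

{\it Proof}. First consider $A=H_{f_1}V^\kappa(\fg\ltimes U)$, following \cite[Section 4]{KW}.
Grade $\fg$ and $U$ by $x_1$. Give $U_j$ the conformal weight $m-j$, where $m$ is so large that
these weights exceed $1$.

As a complex, $C_{f_1}(V^\kappa(\fg\ltimes U))$ is the tensor product of two subalgebras. The first
is generated by the fields $\varphi_\xi$ and $d\varphi_\xi$, and has cohomology $\IC$. The second,
$C_-$, is freely generated by the ghost-corrected currents $\widehat v$ for $v\in\fg_{\leq0}$, by
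$E=\fg_{1/2}$, by the ghosts $\varphi^j$, and by $U$. The only addition to \cite{KW} is $U$. It is
compatible with this decomposition, since $[\widehat v_\lambda u]=v\cdot u$ and
$du=\sum_j(\xi_j\cdot u)\varphi^j$.

All generators of $C_-$ have positive weight. Filter $C_-$ increasingly by the sum of the weights
of the generators in a monomial, not counting derivatives. The associated graded algebra is
supercommutative. Filter the latter by powers of its augmentation ideal. Both filtrations are
finite on each weight space. The resulting differential is induced by the linear map
\[
\fg_{\leq0}\oplus\fg_{1/2}\oplus U\longrightarrow\fg_{>0}^*,\qquad
(v,v',u)\longmapsto\pm(f_1|[v,\cdot])\pm(f_1|[v',\cdot]).
\]
This map is surjective with kernel $\fg^{f_1}\oplus U$. The cohomology at this stage is thus the
free differential algebra on $\fg^{f_1}\oplus U$, placed in degree zero, and both spectral
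sequences degenerate. So $A$ is positively graded and is freely generated by
$\dim\fg^{f_1}+\dim U$ homogeneous elements, which include the currents of $\fb_2$. This proves the
lemma for $L=1$.

For $L>1$, complete reducibility gives a space of strong generators $\fb_2\oplus U'$ of $A$, where
$U'$ is graded and stable under $B_2\times T$, and
\[
\dim U'=\dim\fp_1^{e_1}+\dim U .
\]
Let $F_pA$ be spanned by the normally ordered monomials in the generators and their derivatives for
which the weights of the generators from $U'$ add up to at most $p$. Every vector of conformal
weight $\Delta$ lies in $F_\Delta A$. For $\xi\in\fb_2$ and homogeneous $u,u'\in U'$ one therefore
has
\[
[\xi_\lambda u]\in\xi\cdot u+F_{<\Delta(u)}A[\lambda],\qquad
[u_\lambda u']\in F_{<\Delta(u)+\Delta(u')}A[\lambda].
\]
It follows that $F$ is a vertex algebra filtration by objects of $\KL(\fb_2)$. It also follows that
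$\gr^FA$ is a quotient of $V^{\kappa'}(\fb_2\ltimes U')$, where $\kappa'$ is the level of the
currents.

The functor $H'=H_{f_L}\cdots H_{f_2}$ is exact and commutes with unions. So the subspaces
$H'(F_pA)$ form an exhaustive vertex algebra filtration of $H'(A)$, bounded below. Its associated
graded algebra is a quotient of $H'V^{\kappa'}(\fb_2\ltimes U')$. Apply the inductive hypothesis to
the latter, using the torus $T\times\IC^\times$, where the second factor records the grading of
$U'$. One obtains at most
\[
\sum_{i\geq2}\dim\fp_i^{e_i}+\dim U'=\dim X+\dim U
\]
homogeneous strong generators of $\gr H'(A)$. Their lifts to eigenvectors of $T$ strongly generate
$H'(A)$.
\hfill $\Box$

\section{Norms of semisimple elements}

This section proves \eqref{eq:norm1} and \eqref{eq:norm2}. They express the well-known optimality,
in the sense of Kempf \cite{Ke}, of the Jacobson--Morozov cocharacter. A direct argument is included
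for convenience.

\begin{lemm}\label{normlemm}
Let $h\in\fg$ be semisimple with real eigenvalues on $R$, and let $y\in\fg_{\leq-1}(h)$. Then
$\|x_y\|\leq\|h\|$. If equality holds, $\ad h$ and $\ad x_y$ have the same eigenvalues with
multiplicities. Moreover, $\|x_{y'}\|<\|x_y\|$ for every $y'\in\overline\cO_y\setminus\cO_y$.
\end{lemm}

{\it Proof}. Work in a summand of $R$. Choose a basis adapted to the two increasing filtrations
defined by $x_y$ and $h$. Let $\widetilde x$ and $\widetilde h$ be the diagonal operators which
record the filtration degrees. They have the same eigenvalues as $x_y$ and $h$.

Let $\gr_j$ refer to the filtration by $x_y$. The isomorphism $y^{2j}:\gr_j\to\gr_{-j}$ lowers the
induced $h$-filtration by at least $2j$. Therefore
\[
\tr(\widetilde x\widetilde h)
=\sum_{j>0}j\big(\tr_{\gr_j}\widetilde h-\tr_{\gr_{-j}}\widetilde h\big)
\geq\sum_{j>0}2j^2\dim\gr_j=\tr\widetilde x^2 .
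\]
This gives $\tr\widetilde h^2-\tr\widetilde x^2\geq\tr(\widetilde h-\widetilde x)^2$. Summing over
the summands of $R$, one of which is the adjoint representation, proves the first two claims.

Finally, $\overline\cO_y=G\cdot\fg_{\leq-1}(x_y)$, so $\|x_{y'}\|\leq\|x_y\|$. The eigenvalues of
$\ad x_y$ determine $\dim\cO_y$, and $\dim\cO_{y'}<\dim\cO_y$. Hence equality is impossible.
\hfill $\Box$

\end{document}
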